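\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\alt}{\mathfrak{A}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
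\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\begin{document}

\title{Almost Exponential Bounds in Brauer's Problem 21 for Principal Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the principal $p$-block of a finite group has $k$ irreducible characters and defect group $D$. The known upper bounds for $|D|$ are at least doubly exponential in $k$. We prove that $\log|D|=O(k\log\log k)$, uniformly in $p$, and that $\log|D|=O(k)$ when $p=2$. It follows that a group of order $n$ has at least $c\log n/\log\log\log n$ conjugacy classes, which improves the known bounds in Brauer's Problem 3 even for solvable groups.
\end{abstract}

\maketitle

\section{Introduction}

Brauer's Problem 21 \cite{Bra} asks for an upper bound on the order of a defect group $D$ of a $p$-block $B$ that depends only on the number $k=k(B)$ of irreducible characters in $B$. B.~K\"ulshammer \cite{Kul} found one for $p$-solvable groups, and the case $p=2$ follows from work of K\"ulshammer and G.~R.~Robinson \cite{KR} and of L.~Ruhstorfer \cite{Ruh}. A.~Moret\'o, N.~Rizo and A.~A.~Schaeffer Fry \cite{MRS} settled the problem for principal blocks. Their proof gives $\log|D|\le (k!)^3k^{O(1)}$, and they raised the question of finding asymptotically good bounds. A recent preprint of X.~Fan \cite[Theorem 1.3]{Fan} treats all blocks and obtains $\log|D|\le 3^kk^{O(1)}$. (Logarithms are to base $2$, and implied constants are absolute.)

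Our main result shows that, for principal blocks, $\log|D|$ is at most almost linear in $k$.

\begin{thml}\label{thm:A}
There is an absolute constant $C$ with the following property. Let $G$ be a finite group, $p$ a prime and $D$ a Sylow $p$-subgroup of $G$. If the principal $p$-block of $G$ has $k\ge3$ irreducible characters, then
\[|D|\le(\log k)^{Ck}.\]
If $p=2$, then $|D|\le C^k$.
\end{thml}

The bound is also exponential when $D$ has exponent $p^e$ with $e$ bounded, and when $p\ge\log k$; see Theorem \ref{thm:precise}. In the other direction, there are groups of order $p^p$ with fewer than $p^3$ conjugacy classes \cite{KL}, so $|D|$ can exceed $2^{k^{1/3}}$ for arbitrarily large $k$.

The corresponding question for the number $k(G)$ of conjugacy classes is Brauer's Problem 3, where it is conjectured that $k(G)\ge c\log|G|$. L.~Pyber \cite{Pyb} proved that $k(G)\ge c\log|G|/(\log\log|G|)^8$. The exponent $8$ was lowered to $7$ by T.~M.~Keller \cite{Kel} and to $3+\epsilon$ by B.~Baumeister, A.~Mar\'oti and H.~P.~Tong-Viet \cite{BMT}. For solvable groups Keller reached the exponent $1$, which is the limit of Pyber's method. Since many groups have only one $p$-block, a proof of Theorem \ref{thm:A} has to pass that limit, and we obtain the following as a consequence.

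\begin{thml}\label{thm:B}
There is an absolute constant $c>0$ such that every finite group $G$ of order at least $16$ satisfies
\[k(G)\ge c\,\frac{\log|G|}{\log\log\log|G|}.\]
\end{thml}

Let us describe the method. A group with $k$ classes has fewer than $k$ chief factors in a chief series. We show that only $O(k/\log k)$ of them can lie in an elementary abelian normal subgroup of the groups that concern us. To do so, we apply the orbit-counting lemma to segments of a chief series. Segments of different lengths detect classes with centralizers of different sizes, and about $\log k$ lengths are available. Elements of order prime to $p$ interfere with this count, and controlling them requires the classification of finite simple groups.

Several ingredients come from earlier work. The idea of producing classes from element orders and from Jordan blocks on an elementary abelian normal subgroup, with a separate argument for large exponent, is due to A.~Jaikin-Zapirain \cite{JZ}, who proved a super-logarithmic bound for nilpotent groups. Our reduction to groups with one block is modelled on \cite[Section 3]{MRS}, our use of orbits on subsets follows \cite{Pyb}, and the gain at $p=2$ comes from a count of Brauer--Fowler type \cite{BF}.

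Section \ref{sec:simple} bounds the contribution of the non-abelian composition factors. Section \ref{sec:constrained}, which contains the main argument, deals with groups having a self-centralizing normal $p$-subgroup. Theorems \ref{thm:A} and \ref{thm:B} are deduced in Section \ref{sec:proof}, and Section \ref{sec:last} records what remains open.

\section{Non-abelian composition factors}\label{sec:simple}

In Sections \ref{sec:simple} and \ref{sec:constrained}, $p$ is a prime, $k$ is an integer larger than a suitable absolute constant, and $\lambda=\log k$. We write $B_0(G)$ for the principal $p$-block of $G$. Our first goal is the next estimate.

\begin{thm}\label{thm:simple}
If $k(B_0(G))\le k$, then $\sum_S\log|S|_p=O(k)$, where $S$ runs over the non-abelian factors of a composition series of $G$.
\end{thm}

\subsection{Notation and Known Results}

All groups are finite. We write $k_p(X)$ and $k_{p'}(X)$ for the numbers of classes of $p$-elements and of $p$-regular elements of $X$. Neither increases on passing to a quotient, and $k_{p'}$ is unchanged on factoring out a normal $p$-subgroup. If $M\trianglelefteq X$ has index $i$, then $k(M)\le i\,k(X)$ and $k_p(M)\le i\,k_p(X)$, while Clifford theory gives $k(X)\le i\,k(M)$ and $k_{p'}(X)\le i\,k_{p'}(M)$. The Fitting subgroup, the layer and the solvable radical are denoted by $\bF(X)$, $\bE(X)$ and $\Sol(X)$. The order of $x$ is $o(x)$, and $\pi(n)$ is the number of partitions of $n$.

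\begin{lem}\label{lem:blocks}
Suppose that $k(B_0(G))\le k$, and let $M\trianglelefteq G$.
\begin{enumerate}
\item We have $k(B_0(G/M))\le k$, and $G$ has at most $k$ orbits on $\Irr(B_0(M))$.
\item We have $k_p(G)\le k$.
\item If $p$ divides $|G|$, then $p\le k^2$.
\item If $\bC_G(\bO_p(G))\le\bO_p(G)$, then $G$ has only one $p$-block, so $k(G)\le k$.
\end{enumerate}
\end{lem}

Parts (a) and (d) are standard \cite{Nav}, part (b) is proved in \cite[Section 2.4]{MRS}, and (c) follows from the inequality $k(B_0(G))\ge2\sqrt{p-1}$ of \cite{HSF}.

The \emph{rank} of a simple group $S$ of Lie type will mean the rank $r$ of the ambient algebraic group. If $q$ is the field parameter (a half-integral power of the characteristic for Suzuki and Ree groups) and $d\le r+1$ is the order of the group of outer diagonal automorphisms, then
\begin{equation}\label{eq:lie}
k(S)\ge q^r/d,\qquad|\Out(S)|=O(r\log q),\qquad\log|S|=O(r^2\log q);
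\end{equation}
see \cite[Section 3]{BMT}. For every non-abelian simple group, $\Out(S)$ is solvable of order $O(\log|S|)$ and the Schur multiplier is generated by two elements \cite{GLS}.

\subsection{Principal Blocks of Simple Groups}

Let $S$ be a non-abelian simple group of order divisible by $p$, and let $a(S)$ be the number of $\Aut(S)$-orbits on $\Irr(B_0(S))\setminus\{1_S\}$. A group whose principal block has at most two character degrees is $p$-solvable \cite{Mar}, so $a(S)\ge2$.

\begin{lem}\label{lem:easy}
If $S$ is sporadic, the Tits group, alternating, or of Lie type in characteristic $p$, then $\log|S|_p=O(a(S))$.
\end{lem}

\begin{proof}
We may ignore finitely many groups. Let $S=\alt_n$ with $n>6$, and put $w=\lfloor n/p\rfloor$. The characters in $B_0(\sym_n)$ are labelled by the $p$-tuples of partitions of total size $w$, so there are at least $pw\ge n/2$ of them. At most two lie over any $\sym_n$-orbit in $\Irr(B_0(S))$. Hence $n=O(a(S))$, while $|S|_p\le p^{n/(p-1)}\le2^n$.

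In defining characteristic, $B_0(S)$ contains every irreducible character except the Steinberg character \cite[Theorem 6.18]{CE}. By \eqref{eq:lie}, $q^r=O(a(S)\,r^2\log q)$. Since $(r^2\log q)^2=O(q^r)$, we get $r^2\log q=O(a(S))$.
\end{proof}

\begin{lem}\label{lem:cross}
Let $S$ be of Lie type in characteristic different from $p$, and let $W$ be the Weyl group of the ambient algebraic group. There is an integer $w\ge1$ such that:
\begin{enumerate}
\item $|W|_p\le p^{O(w)}$, and a Sylow $p$-subgroup of $S$ has an abelian subgroup with $O(w)$ generators and index at most $p^{O(w)}$;
\item $\pi(w-1)\le3(a(S)+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r$ be the rank. By \cite[Theorem 4.10.2]{GLS}, a Sylow $p$-subgroup has an abelian normal subgroup with at most $r$ generators and index dividing $|W|$. For exceptional types we can therefore take $w=1$.

For classical types we use the following facts, which are collected in \cite[Section 2.3]{MRS}. The $\Aut(S)$-orbits of unipotent characters have length at most $3$ \cite[Theorem 2.5]{Mal}. If $p=2$, all unipotent characters lie in $B_0(S)$ \cite[Theorem 21.14]{CE} and there are at least $\pi(r-1)$ of them; as $|W|_2\le2^{2r}$, we take $w=r$. If $p$ is odd, a Sylow $p$-subgroup of the associated classical matrix group is isomorphic to one of $C_{p^b}\wr\sym_w$, for some $b,w\ge1$ with $r\le(p-1)(w+1)$, and $B_0(S)$ contains at least $\pi(w)$ unipotent characters. Here $|W|_p\le((r+1)!)_p\le p^{w+1}$.
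\end{proof}

\subsection{The Proof of Theorem \ref{thm:simple}}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
By Lemma \ref{lem:blocks}(a), we may assume that $G$ has no non-trivial $p$-solvable normal subgroup. Its socle is then the direct product of minimal normal subgroups $S_i^{t_i}$ ($1\le i\le n$), with $S_i$ non-abelian simple of order divisible by $p$. Put $a_i=a(S_i)$. Counting orbits on the principal block of the socle gives
\begin{equation}\label{eq:socle}
\prod_{i=1}^n(1+t_ia_i)\le\prod_{i=1}^n\binom{t_i+a_i}{t_i}\le k.
\end{equation}
So $n\le\lambda$ and $\sum t_ia_i\le k$. The non-abelian composition factors above the socle are composition factors of a permutation group of degree $\sum t_i\le k$, so together they contribute at most $\log(k!)_p\le k$. The $S_i$ covered by Lemma \ref{lem:easy} contribute $O(\sum t_ia_i)=O(k)$.

Let $S^t$ be one of the remaining minimal normal subgroups. As $n\le\lambda$, it suffices to prove that $t\log|S|_p=O(\lambda^3\sqrt k)$. Let $p^e$ be the exponent of a Sylow $p$-subgroup of $S$, and take $w$ from Lemma \ref{lem:cross}. Since $\log\pi(w)$ grows like $\sqrt w$, we have $w=O(\lambda^2)$. Lemma \ref{lem:blocks}(c) now gives $\log|S|_p=O(ew\log p)=O(e\lambda^3)$. It remains to see that $te=O(\sqrt k)$.

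Suppose that $t\ge2$, and put $m=\max\{2,e\}$. The multiset of orders of the coordinates of an element of $S^t$ is invariant under $G$. Hence $\binom{t+m}{t}\le k$, by Lemma \ref{lem:blocks}(b) if $m=e$ and by \eqref{eq:socle} if $m=2$. For $t,m\ge2$ we have $\binom{t+m}{t}\ge(tm)^2/24$, so we are done in this case.

Suppose that $t=1$. Let $A=G/\bC_G(S)$, let $\widetilde S$ be the group of inner-diagonal automorphisms of $S$, and put $\bar A=A/(A\cap\widetilde S)$. This group has a cyclic normal subgroup of index at most $6$ \cite[Theorem 2.5.12]{GLS}, so $|\bar A|_p\le36\,k_p(\bar A)\le36k$. Let $x\in S$ have order $p^e$. Elements of a maximal torus that are conjugate in the adjoint algebraic group are conjugate under $W$. Thus the group of automorphisms of $\langle x\rangle$ induced by $\bN_A(\langle x\rangle)$ has order dividing $|W||\bar A|$. Its index in $\Aut(\langle x\rangle)$ is at most $k_p(A)\le k$. Taking $p$-parts gives $p^{e-1}\le36k^2|W|_p$, whence $e=O(\lambda^2)$.
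\end{proof}

\section{Groups with a self-centralizing normal $p$-subgroup}\label{sec:constrained}

For $e\ge1$, put $\theta(e)=1$ if $p=2$, and $\theta(e)=\min\{e,\lceil\log_p\lambda\rceil\}$ if $p$ is odd. This section is devoted to the following result.

\begin{thm}\label{thm:constrained}
Let $P=\bO_p(G)$ have exponent dividing $p^e$, where $e\ge1$. If $\bC_G(P)\le P$ and $k(G)\le k$, then $\log|G|=O(\theta(e)k)$.
\end{thm}

\subsection{Preliminaries}

Put $N=\lambda^5$ and $\Lambda=\log N$. We call a number \emph{small} if it is at most $2^{\Lambda^{O(1)}}$, and a group small if its order is. A product of $\Lambda^{O(1)}$ small numbers is small, and so is the automorphism group of a small group. Small numbers are $k^{o(1)}$.

\begin{lem}\label{lem:top}
If $k(G)\le k$, then $|G:\bF(G)|\le(k\,|G:\Sol(G)|)^{O(1)}$ and $\log|G:\bF(G)|=O(\lambda^4)$.
\end{lem}

\begin{proof}
A solvable group $X$ with $\Phi(X)=1$ has order at most $k(X)^{O(1)}$ \cite[Theorem B]{Kel}. Apply this to the Frattini quotient of $\Sol(G)$, which has at most $k\,|G:\Sol(G)|$ classes. The second claim follows, because $\log|X|=O((\log k(X))^4)$ whenever $\Sol(X)=1$ \cite[Theorem 2.1]{BMT}.
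\end{proof}

\begin{lem}[Babai--Pyber {\cite[Theorem 1]{BP}}]\label{lem:BP}
Let $m\ge5$. If a permutation group of degree $t$ has $s$ orbits on subsets and no alternating composition factor of degree greater than $m$, then $t=O(m\log s)$.
\end{lem}

\begin{lem}\label{lem:square}
If $x\in X$ and $t$ is a power of $2$, then $|\bC_X(x^t)|\le(k(X)|\bC_X(x)|)^t$.
\end{lem}

\begin{proof}
The equation $(ua)^2=a^2$ says that $a$ inverts $u$. So at most $\sum_u|\bC_X(u)|=k(X)|X|$ pairs $(a,b)$ satisfy $a^2=b^2$. Squaring maps the class of $x$ onto that of $x^2$ with fibres of equal size, so exactly $|X||\bC_X(x^2)|/|\bC_X(x)|^2$ of these pairs have both entries conjugate to $x$. Hence $k(X)|\bC_X(x^2)|\le(k(X)|\bC_X(x)|)^2$, and we iterate.
\end{proof}

\begin{lem}\label{lem:sections}
Let $S$ be a non-abelian simple group.
\begin{enumerate}
\item If $a$ is small whenever $p\nmid a$ and $C_a\times C_a$ is a section of $S$, then $S$ is small or of Lie type and rank at most $20$.
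\item If all $p$-regular elements of $S$ have small order, then $S$ is small.
\end{enumerate}
\end{lem}

\begin{proof}
We may ignore finitely many groups. If $S=\alt_n$, let $a$ be the product of the odd primes other than $p$ up to $\sqrt{n/2}$. Then $C_a\times C_a\le\alt_{\lfloor n/2\rfloor}\times\alt_{\lfloor n/2\rfloor}\le S$, and $n=O((\log a)^2)$ by Chebyshev's estimate. If $S$ is classical of rank $r>20$, it has a section $\PSL_m(q)\times\PSL_m(q)$ with $m=\lfloor r/5\rfloor$. The group $\PSL_m(q)$ has elements of the coprime orders
\[\frac{q^m-1}{(q-1)\gcd(m,q-1)}\qquad\text{and}\qquad\frac{q^{m-1}-1}{q-1}.\]
Both are at least $q^{m-2}$, and we let $a$ be one that is prime to $p$. In either case $\log|S|=O((\log a)^3)$. This proves (a), and also (b) for these groups.

A group of rank at most $20$ has a section $\PSL_2(q')$ or ${}^2B_2(q')$ with $\log|S|=O(\log q')$. Such a section has two elements of coprime orders at least $(q'-1)/2$, which completes (b).
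\end{proof}

The next lemma is an application of standard Clifford theory.

\begin{lem}\label{lem:linear}
Let $r$ be a prime, and let $Y$ act faithfully and irreducibly on an $\FF_r$-space $U$ with $|U|\le2^N$. Suppose that $Y$ has at most $N+1$ orbits on $U$ and that its alternating composition factors are small. Let $B$ be a maximal abelian normal subgroup of $Y$. Then $B$ has $\Lambda^{O(1)}$ generators, $Y$ has $\Lambda^{O(1)}$ components, and $|Y:B\,\bE(Y)|$ is small.
\end{lem}

\begin{proof}
The group $Y$ permutes the homogeneous components of any normal subgroup. Considering supports of vectors, we see that it has at most $N+1$ orbits on sets of homogeneous components. By Lemma \ref{lem:BP}, there is an integer $\tau=\Lambda^{O(1)}$ such that every normal subgroup has at most $\tau$ homogeneous components.

The algebra spanned by $B$ is thus a product of at most $\tau$ fields of degree at most $N$. So $B$ has at most $\tau$ generators, and $|Y:\bC_Y(B)|\le\tau!\,N^\tau$ is small.

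Let $F=\bF(\bC_Y(B))$. By maximality, every abelian normal subgroup of $Y$ contained in $F$ lies in $B$, and $\bZ(F)=B$. If $F$ had class $c\ge3$, then $\gamma_{c-1}(F)$ would be abelian and non-central. Hence $F$ has class at most $2$. The group $\bar F$ induced by $F$ on one of its homogeneous components is an $r'$-group with a faithful irreducible character of degree at most $N$, so $|\bar F:\bZ(\bar F)|\le N^2$ by \cite[Theorem 2.31]{Isa}. Therefore $|F:B|\le N^{2\tau}$. At most $|\Aut(F/B)||\Hom(F/B,B)|\le|\Aut(F/B)||F:B|^\tau$ automorphisms of $F$ are trivial on $B$. It follows that $Y_0=\bC_Y(F)$ has small index in $Y$.

Now $\bF(Y_0)=B$ is central in $Y_0$, and $\bE(Y_0)=\bE(Y)=:E$. So $Y_0/BE$ embeds in $\Out(E)$. An absolutely irreducible $E$-module is a tensor product of modules for the components, so at most $\Lambda$ components act non-trivially on each homogeneous component of $E$. Thus $Y$ has $n\le\tau\Lambda$ components. Their simple quotients have order at most $2^{N^2}$, so $|\Out(E)|\le n!\,O(N^2)^n$ is small.
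\end{proof}

\subsection{Thin Chief Factors}

In this subsection and the next we assume the following.

\begin{cond}\label{cond}
We have $k(G)\le k$. With $P=\bO_p(G)$, the group $H=G/P$ satisfies $k|H|^2\le2^N$ and embeds in $\GL_n(p)$ for some $n\le N$.
\end{cond}

This condition passes to $G/M$ for every normal subgroup $M\le P$. Let $V$ be a chief factor of $G$ below $P$. It is an irreducible $H$-module, and $|V|\le k|H|\le2^N$. Let $\mu(V)$ be the number of $G$-orbits of pairs $(s,v)$, where $0\ne v\in V$ and $s\in G$ is a $p$-regular element fixing $v$. Equivalently,
\[\mu(V)=\sum_vk_{p'}(H_v),\]
where $v$ runs over representatives of the non-zero orbits and $H_v$ is the stabilizer. We call $V$ \emph{thin} if $\mu(V)\le N$.

\begin{lem}\label{lem:mu}
We have $\sum_V\mu(V)\le k$, where $V$ runs over the factors of a $G$-chief series of $P$.
\end{lem}

\begin{proof}
Let $s$ run over representatives of the $p$-regular classes, so that $k(G)=\sum_sk_p(\bC_G(s))$. By coprime action, the groups $\bC_V(s)$ are the factors of a $\bC_G(s)$-invariant series of $\bC_P(s)$. So $k_p(\bC_G(s))$ is at least the total number of non-zero $\bC_G(s)$-orbits on these groups. Now sum over $s$.
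\end{proof}

We say that a positive integer is \emph{tame} if it is prime to $p$, has at most $\Lambda$ prime divisors, and has no prime power divisor greater than $N^2$. Tame integers are at most $N^{2\Lambda}$, hence small.

\begin{lem}\label{lem:stab}
Let $V$ be thin, let $0\ne v\in V$, and put $X=H_v/\bO_p(H_v)$.
\begin{enumerate}
\item Every $p$-regular element of $H_v$ has tame order.
\item The index $|X:\bF(X)|$ is small.
\end{enumerate}
\end{lem}

\begin{proof}
(a) As $k_{p'}(H_v)\le N$, the order of a $p$-regular element has at most $N$ divisors, and so at most $\Lambda$ prime divisors. In the representation of Condition \ref{cond}, the $p$-regular elements of $H_v$ have at most $N^2$ eigenvalues in all. If one of them has prime power order $m$, then every $m$th root of unity is an eigenvalue of one of its powers. Hence $m\le N^2$.

(b) We have $k_{p'}(X)\le N$, and $\bF(X)$ is a $p'$-group. By (a) and Lemma \ref{lem:sections}(b), the non-abelian composition factors of $X$ are small.

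We claim that a $p$-element $g\in X$ induces an automorphism of order at most $2N$ on $\bF(X)$. If $Z\le\GL_n(p)$, then $Z/\bO_p(Z)$ also embeds in $\GL_n(p)$, by its action on the composition factors. Apply this first to $H_v$ and then to $Z=\bF(X)\langle g\rangle$. By \cite[Theorem B]{HH}, a $p$-element of order $m$ in a solvable linear group in characteristic $p$ with trivial $\bO_p$ has minimal polynomial of degree at least $m(1-1/p)$. Since $\bO_p(Z)$ centralizes $\bF(X)$, the claim follows.

The centralizer in $X$ of the socle of $X/\Phi(X)$ is $\bF(X)$. Write this socle as a direct product of minimal normal subgroups. Each contains a non-trivial $p$-regular element, so there are at most $\Lambda$ of them. It suffices to show that $Y=X/\bC_X(U)$ is small for each such subgroup $U$.

If $U=S^t$ is non-abelian, then supports of $p$-regular elements show that $X$ has at most $N$ orbits on sets of simple factors. Lemma \ref{lem:BP} gives $t=\Lambda^{O(1)}$, so $U$ and $Y$ are small. If $U$ is abelian, it is a $p'$-group of order at most $|H|\le2^N$ on which $Y$ has at most $N$ orbits. So Lemma \ref{lem:linear} applies. The layer of $Y$ is small, because it has $\Lambda^{O(1)}$ components and each is small. The subgroup $B$ has $\Lambda^{O(1)}$ generators, and it has small exponent by (a) and the claim. Hence $Y$ is small.
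\end{proof}

A single thin factor already restricts the whole group.

\begin{prop}\label{prop:thin}
Suppose that there is a thin chief factor $V$. Then:
\begin{enumerate}
\item $|G:\Sol(G)|\le k^{O(1)}$;
\item the number of classes of elements of tame order in $G$ is small.
\end{enumerate}
\end{prop}

\begin{proof}
Put $K=\bC_H(V)$ and $Y=H/K$. Fix $0\ne v\in V$ and let $X=H_v/\bO_p(H_v)$. As $\bO_p(K)\le\bO_p(H)=1$, the group $K$ centralizes $\bO_p(H_v)$ and embeds in $X$ as a normal subgroup.

\medskip
\textit{Step 1. Every nilpotent $p'$-subgroup $R$ of $Y$ has subgroups $R_1\trianglelefteq R_0$ such that $|R:R_0|\le N$, $R_0/R_1$ is cyclic, and $R_1$ fixes a non-zero vector of $V$.}

The action of $R$ on $V\otimes\overline{\FF}_p$ is monomial. Let $R_0$ be the stabilizer of a line in a monomial decomposition, and let $R_1$ be its kernel on that line. The dimension of the fixed space of $R_1$ is unchanged by field extension.

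\medskip
\textit{Step 2. Every non-abelian composition factor of $Y$ is small or of Lie type and rank at most $20$. In particular, Lemma \ref{lem:linear} applies to $Y$ and $V$.}

Suppose that $W=C_a\times C_a$ is a section of $Y$, with $p\nmid a$. A subgroup $R$ that is minimal subject to mapping onto $W$ does so with kernel in $\Phi(R)$, and is therefore a nilpotent $p'$-group. Let $W_0$ and $W_1$ be the images of $R_0$ and $R_1$. Then $W_0$ has index $i\le N$, so it contains the subgroup $W^i\cong C_b\times C_b$ of $i$th powers, where $b\ge a/N$. Since $W^i/(W^i\cap W_1)$ is cyclic, $W_1$ contains an element of order $b$. By Lemma \ref{lem:stab}(a), $b$ is tame, so $a$ is small. Now use Lemma \ref{lem:sections}(a).

\medskip
\textit{Step 3. Part {\rm(a)} holds.}

By Lemma \ref{lem:stab}(b), $|K:\bF(K)|$ is small. Together with Step 2 and Lemma \ref{lem:linear}, this shows that $G$ has $\Lambda^{O(1)}$ non-abelian composition factors, each small or of rank at most $20$. Let $S_1\times\dots\times S_n$ be the socle of $G/\Sol(G)$, and let $k_i$ be the number of $\Aut(S_i)$-orbits on $S_i$. Then
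\[|G:\Sol(G)|\le n!\prod|\Aut(S_i)|\qquad\text{and}\qquad\prod k_i\le n!\,k.\]
For groups of rank at most $20$, \eqref{eq:lie} gives $|\Aut(S_i)|\le k_i^{O(1)}$. The product of the other terms $|\Aut(S_i)|$ is small, and so is $n!$.

\medskip
\textit{Step 4. If $r\ne p$ is prime, every $r$-subgroup $T$ of $Y$ that fixes a non-zero vector is small.}

The exponent of $T$ is at most $N^2$. In the notation of Lemma \ref{lem:linear}, both $T\cap B$ and $|T:T\cap B\,\bE(Y)|$ are therefore small. The group $B\,\bE(Y)/B$ is a direct product of $\Lambda^{O(1)}$ simple groups $S$. So it suffices to show that an $r$-subgroup of such an $S$ is small if it has exponent at most $N^2$.

By Step 2, we may assume that $S$ is of Lie type and rank at most $20$. If its characteristic is not $r$, then its $r$-subgroups have abelian subgroups of bounded index with at most $20$ generators \cite[Theorem 4.10.2]{GLS}, and we are done. Otherwise $S$ has a non-trivial projective representation of degree at most $N$ in non-defining characteristic. With finitely many exceptions such a degree is at least $(q-1)/2$, by \cite{LS}. So $S$ itself is small.

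\medskip
\textit{Step 5. The number of classes of elements of tame order in $Y$ is small.}

Let $r\ne p$ be prime, let $m\le N^2$ be a power of $r$, and let $R\le Y$ be an $r$-subgroup. By Steps 1 and 4, $R$ has a cyclic subgroup of small index $i$. Each conjugate meets it in a subgroup of index at most $i$, and its subgroups form a chain. So its core $Z$ has index at most $i^2$ in $R$.

Suppose that $g\in R$ and $g^m=1$. For $z\in Z$ we have $(gz)^m=\nu(z)$, where $\nu(z)=z^{g^{m-1}}\cdots z^gz$. Thus the $Z$-classes of solutions of $x^m=1$ in $gZ$ correspond to the elements of $\ker\nu/[Z,g]$. This cyclic group has order at most $m$, because $\nu(z)\equiv z^m$ modulo $[Z,g]$. So $R$ has at most $i^2m$ classes of solutions. By Sylow's theorem, every subgroup of $Y$ has a small number of classes of elements of order $m$.

An element of a given tame order is a product of at most $\Lambda$ commuting elements of prime power order. Choose these one at a time, each up to conjugacy in the centralizer of the preceding ones. This leaves a small number of possibilities, and the number of tame integers is small as well.

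\medskip
\textit{Step 6. Part {\rm(b)} holds.}

By Lemma \ref{lem:stab}(a), at most $\Lambda$ primes divide $|\bF(X)|$. By Step 4, the image of $\bF(X)$ in $H_v/K\bO_p(H_v)$ is therefore small. Lemma \ref{lem:stab}(b) now shows that $|H_v:K\bO_p(H_v)|$ is small. As $K\bO_p(H_v)$ fixes every class of $K$ and $k_{p'}(H_v)\le N$, we conclude that $k_{p'}(K)$ is small.

Let $y\in Y$ have tame order, and let $M$ be the preimage of $\langle y\rangle$ in $H$. Every $p$-regular class of $H$ that maps to the class of $y$ meets $M$, and $k_{p'}(M)\le o(y)k_{p'}(K)$ is small. By Step 5, (b) holds for $H$. Finally, $G\to H$ induces an order-preserving bijection on $p$-regular classes.
\end{proof}

\subsection{Abelian Normal Subgroups}

If $A$ is a normal section of $G$, we write $\ell(A)$ for the length of a $G$-chief series of $A$. Clearly $\ell(A)<k$. The next proposition gains a factor $\log k$.

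\begin{prop}\label{prop:key}
Let $A\le P$ be an abelian normal subgroup of $G$. If $A$ is elementary abelian or $p=2$, then $\ell(A)=O(k/\lambda)$.
\end{prop}

\begin{proof}
Let $A=A_0>A_1>\dots>A_h=1$ be a $G$-chief series. Put $V_j=A_{j-1}/A_j$, and $A_m=1$ for $m>h$. Let $J$ be the set of $j$ for which $V_j$ is thin. By Lemma \ref{lem:mu}, $h-|J|\le k/N$. So we must bound $|J|$, and we may assume that $J\ne\emptyset$.

Let $\cS$ be a set of representatives of the classes of elements of tame order in $G$. By Proposition \ref{prop:thin}(b), the number $\rho=N^2|\cS|$ is small. For $s\in\cS$, let $\cC_s$ be a set of representatives, each with $p'$-part $s$, of the classes of $G$ whose $p'$-part is conjugate to $s$. Then $\sum_s|\cC_s|\le k$. Let $\cW$ be the set of powers of $2$ in $[k^{1/4},k^{1/2}]$. As $k$ is large, $\lambda/5\le|\cW|\le\lambda$, and every $w\in\cW$ exceeds $\rho$. We put
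\[n_s=\log|\bC_A(s)|,\qquad c(y)=N+\log|\bC_G(y)|,\qquad\sigma_s(w)=\sum_{\substack{y\in\cC_s\\c(y)\le4w}}c(y).\]

\medskip
\textit{Step 1. If $y\in\cC_s$, then $n_s\le c(y)\,|\bC_G(y):\bC_A(y)|$.}

Write $y=su$, where $u$ is the $p$-part, and let $t$ be the order of $uA$ in $G/A$. Then $t\le|\bC_G(y):\bC_A(y)|$, so it suffices to show that $n_s\le t\,c(y)$.

If $A$ is elementary abelian, then $(u-1)^t=u^t-1=0$ on $\bC_A(s)$. Hence $|\bC_A(s)|\le|\bC_A(y)|^t$. If $p=2$, put $X=\bC_G(s)$. We have $k_p(X)\le k(G)$, and so
\[k(X)\le|H|\,k(\bC_P(s))\le|H|^2k_p(X)\le2^N.\]
Since $u^t\in A$ centralizes $\bC_A(s)$ and $\bC_X(u)=\bC_G(y)$, Lemma \ref{lem:square} gives $n_s\le t\,c(y)$.

\medskip
\textit{Step 2. Choice of a representative in each thin factor.}

Let $j\in J$. Choose $0\ne v_j\in V_j$, let $G_j$ be its stabilizer in $G$, and put $X_j=G_j/\bO_p(G_j)$. By Lemma \ref{lem:stab}(b), $|X_j:\bF(X_j)|$ is small. By the Schur--Zassenhaus theorem, some $p'$-subgroup of $G_j$ maps onto $\bF(X_j)$. By coprime action, this subgroup centralizes an element $x_j$ of the coset $v_j$.

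For $m\ge j$, let $G_{j,m}\le G_j$ be the stabilizer of $x_jA_m$. Let $f_{j,m}(s)$ be the proportion of elements of $G_{j,m}$ whose $p'$-part is $G$-conjugate to $s$. By Lemma \ref{lem:stab}(a), $\sum_{s\in\cS}f_{j,m}(s)=1$. Also, $f_{j,m}(s)=0$ if $\bC_{V_j}(s)=0$.

Two $p$-regular elements of $G_j$ with the same image in $X_j$ are conjugate. So the function $f_{j,m}$ depends only on the image of $G_{j,m}$ in $X_j$. These images decrease as $m$ grows, and all contain $\bF(X_j)$. Hence $f_{j,m}\ne f_{j,m+1}$ for only $\Lambda^{O(1)}$ values of $m$.

Call $w\in\cW$ \emph{stable for $j$} if $f_{j,m}$ is the same for all $m$ with $w/\rho\le m-j\le w\rho$. Each change in $f_{j,m}$ affects at most $2\log\rho+1$ values of $w$. So only $\Lambda^{O(1)}$ values are not stable for $j$, and this is less than $|\cW|/2$. Put $f_j^w=f_{j,j+w}$ if $w$ is stable for $j$, and $f_j^w=0$ otherwise. Then
\begin{equation}\label{eq:lower}
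\sum_{s\in\cS}\sum_{w\in\cW}\sum_{j\in J}f_j^w(s)\ge\frac{|J|\lambda}{10}.
\end{equation}

In the next two steps we fix $s\in\cS$ and $w\in\cW$, and write $Q_m=\bC_{A_m}(s)$. By coprime action, $Q_a/Q_m\cong\bC_{A_a/A_m}(s)$ for $a\le m$.

\medskip
\textit{Step 3. If $a<m$ and $1<|Q_a:Q_m|\le2^{2w}$, then}
\[\sum_{j\in J,\ a<j\le m}f_{j,m}(s)\le\frac{\sigma_s(w)}{n_s}+k2^{-w}.\]

Let $L=A_a/A_m$. We count the pairs $(x,y)\in L\times G$ such that $y$ fixes $x$ and has $p'$-part conjugate to $s$. The elements $x_jA_m$ with $j\in J$ and $a<j\le m$ lie in distinct orbits, and the orbit of $x_jA_m$ accounts for $|G|f_{j,m}(s)$ pairs. Counting by $y$ instead, we obtain
\[\sum_{j\in J,\ a<j\le m}f_{j,m}(s)\le\sum_{y\in\cC_s}\frac{|\bC_L(y)|}{|\bC_G(y)|}.\]
If $c(y)>4w$, then $|\bC_G(y)|>2^{3w}$, while $|\bC_L(y)|\le|\bC_L(s)|\le2^{2w}$. These terms contribute at most $k2^{-w}$. Since $L$ is a $y$-invariant section of $A$, we always have $|\bC_L(y)|\le|\bC_A(y)|$. So each remaining term is at most $c(y)/n_s$, by Step 1.

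\medskip
\textit{Step 4. We have}
\[\sum_{j\in J}f_j^w(s)\le\frac{\sigma_s(w)}{w}+\frac{4k}{N|\cS|}.\]

Put $m_0=0$. For as long as possible, let $m_i>m_{i-1}$ be minimal with $|Q_{m_{i-1}}:Q_{m_i}|\ge2^w$. This produces $b\ge0$ intervals $(m_{i-1},m_i]$, where $b\le h\le k$ and $b\le n_s/w\le kN/w$. As $|V_j|\le2^N\le2^w$, Step 3 applies to each interval.

Call $j$ \emph{active} if $Q_{j-1}\ne Q_j$. Only active indices contribute to the sum, and each contributes at most $1$. Each interval contains at most $w$ of them. We discard the following active indices:
\begin{itemize}
\item those with $j>m_b$, of which there are at most $w\le\sqrt k$;
\item those in an interval of length greater than $w\rho$, of which there are at most $w\cdot k/(w\rho)=k/\rho$;
\item those with $0\le m_i-j<w/\rho$ for some $i\ge1$, of which there are at most $2bw/\rho\le2kN/\rho$.
\end{itemize}
Any remaining active $j\in J$ lies in an interval $(m_{i-1},m_i]$ with $w/\rho\le m_i-j\le w\rho$, so $f_j^w(s)\le f_{j,m_i}(s)$. By Step 3,
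\[\sum_{j\in J}f_j^w(s)\le\frac{\sigma_s(w)}{w}+k^22^{-w}+\sqrt k+\frac{3k}{N|\cS|}.\]
The claim follows, since $w\ge k^{1/4}$ and $N|\cS|$ is small.

\medskip
\textit{Step 5. Conclusion.}

The members of $\cW$ are distinct powers of $2$, so
\[\sum_{w\in\cW}\frac{\sigma_s(w)}{w}=\sum_{y\in\cC_s}c(y)\sum_{\substack{w\in\cW\\w\ge c(y)/4}}\frac1w\le8|\cC_s|.\]
Summing Step 4 over $s$ and $w$ and using \eqref{eq:lower}, we get $|J|\lambda/10\le8k+4k\lambda/N\le9k$.
\end{proof}

For odd $p$ we also need to handle large exponent. If $A$ is an abelian normal $p$-subgroup of $G$, put $\ell_i=\ell(A^{p^i}/A^{p^{i+1}})$. The $p$th power map shows that $\ell_0\ge\ell_1\ge\cdots$.

\begin{lem}\label{lem:exponent}
For every $a\ge1$ we have $\ell_{2a-1}\le2k/p^a$.
\end{lem}

\begin{proof}
We may assume that $A^{p^{2a}}=1$. Put $L=A^{p^a}$. Since
\[k(G)|G|=\sum_{y\in G}|\bC_G(y)|=\sum_{y\in G}\ \sum_{x\in\bC_L(y)}|\bC_G(y):\bC_L(y)|,\]
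we have
\begin{equation}\label{eq:average}
k(G)\ge\sum_x\frac1{|\bC_G(x)|}\sum_{y\in\bC_G(x)}o(yL),
\end{equation}
where $x$ runs over representatives of the $G$-classes in $L$.

Let $x\in L$ have order $p^a$, let $y\in\bC_G(x)$, and put $m=p^{a-1}|G|_{p'}$. For $z\in A$ we have $(yz)^m=y^m\nu(z)$, where $\nu$ is the endomorphism $z\mapsto z^{y^{m-1}}\cdots z^yz$ of $A$. If $\nu(A)\le L$, then $\nu(L)=\nu(A)^{p^a}=1$, which contradicts $\nu(x)=x^m\ne1$. So $(yz)^m\in L$ for at most half of the $z\in A$. For all other $z$, the order of $yzL$ is divisible by $p^a$. As $\bC_G(x)$ is a union of cosets of $A$, the term for $x$ in \eqref{eq:average} is at least $p^a/2$.

The $p^{a-1}$th powers of the elements of order $p^a$ in $L$ are the non-trivial elements of $A^{p^{2a-1}}$. So there are at least $\ell_{2a-1}$ such terms.
\end{proof}

\begin{cor}\label{cor:abelian}
If $A\le P$ is an abelian normal subgroup of $G$ of exponent dividing $p^e$, then $\ell(A)=O(\theta(e)k/\lambda)$.
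\end{cor}

\begin{proof}
For $p=2$ this is Proposition \ref{prop:key}. For odd $p$, that proposition, applied in $G/A^{p^{i+1}}$, gives $\ell_i=O(k/\lambda)$ for all $i$. Hence $\ell(A)=O(ek/\lambda)$. With $a=\lceil\log_p\lambda\rceil$, Lemma \ref{lem:exponent} gives $\sum_{i\ge2a-1}\ell_i\le8k/p^a\le8k/\lambda$. So also $\ell(A)=O(ak/\lambda)$.
\end{proof}

\subsection{The Proof of Theorem \ref{thm:constrained}}

\begin{proof}[Proof of Theorem \ref{thm:constrained}]
Since $\bC_G(P)\le P$, we have $\bF(G)=P$, and $H=G/P$ acts faithfully on $P/\Phi(P)$. By Lemma \ref{lem:top}, $\log|H|=O(\lambda^4)$. Moreover $|P/\Phi(P)|\le k(P)\le k|H|$. As $k$ is large, Condition \ref{cond} holds.

If no chief factor below $P$ is thin, then $\log|V|\le N<\mu(V)$ for each of them. Lemma \ref{lem:mu} gives $\log|P|\le k$, and we are done.

Otherwise, Proposition \ref{prop:thin}(a) and Lemma \ref{lem:top} show that $|H|\le k^{O(1)}$. Each lower central factor of $P$ is central in a quotient of $P$, so its order is at most $k(P)\le k^{O(1)}$. Thus $\log|G|=O(c\lambda)$, where $c\ge1$ is the nilpotency class of $P$. The subgroup $A=\gamma_{\lfloor c/2\rfloor+1}(P)$ is abelian and normal in $G$, and $\ell(A)\ge c/2$. By Corollary \ref{cor:abelian}, $c=O(\theta(e)k/\lambda)$.
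\end{proof}

\section{Proofs of Theorems A and B}\label{sec:proof}

Theorem \ref{thm:A} is contained in the following sharper statement.

\begin{thm}\label{thm:precise}
Let $D$ be a Sylow $p$-subgroup of $G$, of exponent $p^e$, and suppose that $k=k(B_0(G))\ge3$. If $p=2$, then $\log|D|=O(k)$. If $p$ is odd, then
\[\log|D|=O\bigl(k\cdot\min\{e,\lceil\log_p\log k\rceil\}\bigr).\]
\end{thm}

\begin{proof}
Note that $e\ge1$. Replacing $k$ by the maximum of $k$ and an absolute constant affects only the implied constants. So we may assume that $k$ is large and $k(B_0(G))\le k$.

Define normal subgroups of $G$ by $K_0=1$ and
\[O_i/K_{i-1}=\bO_{p'}(G/K_{i-1}),\qquad K_i/O_i=\bE(G/O_i).\]
Let $K$ be the term at which this series stabilizes. The generalized Fitting subgroup of $G/K$ is a $p$-group, so $\bO_p(G/K)$ contains its centralizer. By Lemma \ref{lem:blocks}, $k(G/K)\le k$. Theorem \ref{thm:constrained} gives $\log|G/K|=O(\theta(e)k)$.

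Each $K_i/O_i$ is a central product of quasisimple groups. The Schur multiplier of a simple group $S$ has at most two generators and exponent dividing $|S|$, so its $p$-part is at most $|S|_p^2$. Hence $|K|_p\le\prod_S|S|_p^3$, where $S$ runs over the non-abelian composition factors of $G$. By Theorem \ref{thm:simple}, $\log|K|_p=O(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first show that $\log|G|=O(k\log\log k)$ whenever $k\ge k(G)$ is large. Put $\lambda=\log k$. By Lemma \ref{lem:top}, $\log|G:\bF(G)|=O(\lambda^4)$. Every chief factor $V$ below $\bF(G)$ is centralized by $\bF(G)$. So $|V|\le k|G:\bF(G)|$, and $\log|V|=O(\lambda^4)$.

Counting the $G$-classes in $\bF(G)$ gives $\prod_p(1+\ell(\bO_p(G)))\le k$. Hence at most $\lambda$ primes divide $|\bF(G)|$, and $\ell(\bO_p(G))\le\sqrt k$ for all but at most one of them. The primes satisfying this inequality contribute $O(\lambda^5\sqrt k)$ to $\log|\bF(G)|$. The remaining prime, if there is one, contributes $O(k\log\log k)$ by the proof of Theorem \ref{thm:precise}, since its principal block has at most $k$ irreducible characters.

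As $|G|\ge16$, we have $k(G)\ge3$, and it follows that $\log|G|=O(k(G)\log\log k(G))$. If $k(G)\ge\log|G|$, there is nothing to prove. Otherwise $\log\log k(G)\le\log\log\log|G|$, and the theorem follows.
\end{proof}

\section{On the factor $\log\log k$}\label{sec:last}

We have not been able to remove the factor $\log\log k$ for odd primes. It enters only through Corollary \ref{cor:abelian}, where an abelian normal subgroup is cut into elementary abelian layers. The restriction on $A$ in Proposition \ref{prop:key} is used only in Step 1 of its proof. If the inequality of that step held, up to an absolute constant, for every abelian $A$, then our arguments would give $|D|\le C^{k(B_0(G))}$ for all primes, as well as the conjectured bound $k(G)\ge c\log|G|$. For $p=2$ that inequality comes from Lemma \ref{lem:square}, and we know of no substitute for odd $p$.

Our results concern principal blocks only. For arbitrary blocks, the best bound we know is the doubly exponential one of \cite{Fan}.

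\end{document}
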